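\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,a4wide}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\hh}{\mathbb H}
\newcommand{\rr}{\mathbb R}
\newcommand{\cc}{\mathbb C}
\newcommand{\pl}{\partial}
\newcommand{\db}{\bar\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\pk}{\mathfrak p}
\newcommand{\dg}{\mathfrak D}
\newcommand{\V}{\mathcal V}
\newcommand{\En}{\mathcal E}
\newcommand{\D}{\mathcal D}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\FP}{FP}
\DeclareMathOperator{\RE}{Re}

\begin{document}

\title[Selberg zeta function and the convex core]{Special values of the Selberg zeta function and the convex core of convex co-compact hyperbolic $3$-manifolds}
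\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the growth of the special values at negative integers of the Selberg zeta function $Z$ of a convex co-compact hyperbolic $3$-manifold of infinite volume. Outside a proper real analytic subset of each deformation space, the first non-zero Taylor coefficient of $Z$ at $-n$ satisfies $\log|Z^*(-n)|=-\frac{n^3}{3\pi}(\Vol(C)-\frac12\ell_b)+o(n^3)$, where $C$ is the convex core and $\ell_b$ is the length of its bending lamination. The zeros of $Z$ thus determine the dual volume of the convex core. On the way we prove a functional equation for $Z$, and we find the asymptotics of the determinants of the conformal powers of the Laplacian on the boundary.
\end{abstract}
\maketitle

\section{Introduction}

Special values of zeta functions built from closed geodesics carry global geometric information. On closed hyperbolic manifolds they give the eta invariant (Millson \cite{Mi}) and the analytic torsion (Fried \cite{Fr}). Guillarmou, Moroianu and Park \cite{GMP} carried Millson's formula over to convex co-compact manifolds, and linked it in dimension $3$ to Zograf's factorization formula (see also \cite{MT}). These results concern central values. The volume is encoded far out on the negative real axis.

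Let $X=\Gamma\backslash\hh^3$ be an oriented convex co-compact hyperbolic manifold, with $\Gamma$ non-elementary. Its Selberg zeta function is the meromorphic extension of
\[
Z_X(s)=\prod_{\gamma}\prod_{a,b\geq0}\big(1-e^{-(s+a+b)\ell(\gamma)}e^{i(a-b)\theta(\gamma)}\big),\qquad \RE s>2,
\]
where $\gamma$ runs over primitive conjugacy classes and $\ell+i\theta$ is the complex length. If $X$ is closed, then $|Z_X(1-\mu)|=\exp(-\Vol(X)\mu^3/3\pi)|Z_X(1+\mu)|$ for real $\mu$, so the values at negative integers give the volume. M\"uller's theorem \cite{Mu} on the growth of twisted torsions is a statement of the same kind.

From now on $X$ has infinite volume. The divisor of $Z_X$ is known from Patterson--Perry \cite{PP} and Bunke--Olbrich \cite{BO}, but to our knowledge its special values have not been related to a volume. The obvious candidate is the renormalized volume $V_R(X)$, which does appear in the functional equation. We find that it is cancelled exactly by the determinant of the scattering operator. What remains is the \emph{dual volume} of the convex core $C$ (see \cite{KS,Ma}),
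\[
V^*(X):=\Vol(C)-\tfrac12\,\ell_b ,
\]
where $\ell_b$ is the length of the measured bending lamination of $\pl C$.

Let $\Omega$ be the domain of discontinuity of $\Gamma$. We call $X$ \emph{exceptional} if some component of $\Omega$ has an antiholomorphic local homeomorphism to the Riemann sphere which commutes with its stabilizer. This happens for instance when the component is a round disc. In each quasiconformal deformation space, the exceptional manifolds lie in a proper real analytic subset (Lemma \ref{ample}).

\begin{theorem}\label{th1}
Assume that $X$ is not exceptional. For all large integers $n$, the function $Z_X$ vanishes at $s=-n$ to order exactly $|\chi(X)|(n+1)^2$, and its first non-zero Taylor coefficient $Z_X^*(-n)$ satisfies
\[
\lim_{n\to\infty}\frac{\log|Z_X^*(-n)|}{n^3}=-\frac1{3\pi}\Big(\Vol(C)-\frac12\,\ell_b\Big).
\]
\end{theorem}

The formula agrees with the closed case. It also agrees with the elementary case of a pure translation of length $\ell$, where $\ell_b=2\pi\ell$ and the product above gives the limit $\ell/3$.

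The function $Z_X$ is a quotient of entire functions of finite order \cite{PP} and tends to $1$ as $s\to+\infty$, so its divisor determines it. When the boundary is incompressible, one has $\ell_b\leq12\pi|\chi(X)|$ and $V^*\leq V_R\leq\Vol(C)$ by \cite{BBB}. We deduce

\begin{corollary}
Among non-exceptional manifolds, the divisor of $Z_X$ determines $V^*(X)$. If the boundary is incompressible, it determines both $\Vol(C)$ and $V_R(X)$ up to an error of at most $6\pi|\chi(X)|$.
\end{corollary}

The main step concerns the conformal boundary alone. At the integer $k$ the normalized scattering operator is a differential operator $P_k$, equal to the $k$-th power of the flat Laplacian in the charts given by $\Omega$. Let $\D_k$ be its determinant relative to the same operator for the Fuchsian projective structure, as defined in \eqref{defD}.

\begin{theorem}\label{th2}
If $X$ is not exceptional, then $P_k$ is invertible for large $k$, and
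\[
\lim_{k\to\infty}k^{-3}\log\D_k=\frac1{3\pi}\big(V_R(X)-V^*(X)\big).
\]
\end{theorem}

Theorem \ref{th1} does not cover the exceptional manifolds, for which $P_k$ has a kernel, and it says nothing about $Z_X$ between the integers.

In Section \ref{s:fe} we prove the functional equation. We adapt the Maass--Selberg argument of \cite{PP} and \cite[\S6]{GMP}; the even-dimensional analogue is due to Guillarmou \cite{Gu}. In Section \ref{s:ruled} we turn $\D_k$ into a Quillen metric on a ruled surface over the boundary. In Section \ref{s:asym} we obtain its asymptotics by the method of Berman--Boucksom \cite{BB}, using the torsion estimates of Bismut--Vasserot \cite{BV1,BV2}. The convex core enters here: the extremal plurisubharmonic weight turns out to be the Apollonian weak metric of $\Omega$ (see \cite{Be}), which is the support function of the convex hull of the limit set. In Section \ref{s:energy} we show that its Monge--Amp\`ere energy is the dual volume.

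We mention two related works. Borthwick \cite{Bo} bounded the growth of scattering determinants on surfaces in terms of the lengths of the funnels. Lee \cite{Le} studies the asymptotics of a regularized analytic torsion on convex co-compact manifolds.

\section{Maass--Selberg relation and functional equation}\label{s:fe}

\subsection{Notation}
Let $Y=\Gamma\backslash\Omega$, with its hyperbolic metric $h$. Its projective structure differs from the Fuchsian one by a holomorphic quadratic differential $q$. Let $F$ be the disjoint union of the Fuchsian manifolds $Y_i\times\rr$ over the components $Y_i$ of $Y$. Its conformal boundary is $Y\sqcup Y$, with $q=0$.

Let $x$ be the geodesic boundary defining function associated with $h$, and let $m_T(y)$ be the point with coordinates $(x,y)=(2e^{-T},y)$. In $F$ this point is at distance $T$ from the totally geodesic surface. For any $q$, it is the image of the Fuchsian point under the M\"obius map which osculates the developing map at $y$. This defines $m_T(y)\in\hh^3$ for all $T\in\rr$, as in Epstein's construction. The area form of $\{x=\eps\}$ is
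\begin{equation}\label{area}
\eps^{-2}\big(1+\tfrac12\eps^2+O(\eps^4)\big)\,dv_h ,
\end{equation}
and $V_R(X)=\lim_{\eps\to0}\big(\Vol_X(x>\eps)-\frac12\Vol_F(x>\eps)\big)$.

We recall the scattering theory of the Laplacian from \cite{GZ,PP,GrZ}. Let $R(\mu)=(\Delta+\mu^2-1)^{-1}$, extended meromorphically. The Eisenstein operator $E(\mu)$ and the scattering operator $S(\mu)$ satisfy $(\Delta+\mu^2-1)E(\mu)=0$, $S(\mu)S(-\mu)=1$, and
\begin{equation}\label{expE}
E(\mu)f\sim x^{1-\mu}(f+\cdots)+x^{1+\mu}(S(\mu)f+\cdots),\qquad
2\mu\big(R(\mu)-R(-\mu)\big)=E(\mu)E(-\mu)^t .
\end{equation}
For $m=(\xi,t)$ in the half-space model, let $\pk(m,z)=t/(t^2+|\xi-z|^2)$ be the Poisson kernel. It is a density of weight one in $z$, which in this section we trivialize by $h$. With a radial cutoff $\chi$ near the diagonal of $Y\times Y$, the kernel of $E(\mu)$ at $m=(x,y)$ near $Y$ satisfies
\begin{equation}\label{param}
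E(\mu;m,y')-\tfrac\mu\pi\,\chi(y,y')\,\pk(m,y')^{1+\mu}\in x^{1+\mu}C^\infty .
\end{equation}
Hence $S(\mu)$ differs by a smoothing operator from the operator $S^0(\mu)$ with kernel $\frac\mu\pi\chi\,(\pk/x)^{1+\mu}|_{x=0}$.

Write $y'=\exp_yv$ and $\varrho^2=x^2+|v|^2$. The function $x/\pk$ is smooth and equals $\varrho^2+O(\varrho^4)$. Its dependence on $q$ starts with the quartic terms, so by rotation invariance
\begin{equation}\label{spin}
\pk_q/\pk_0=1+b(x,|v|)\RE\big(q(y)v^2\big)+O(\varrho^3),
\end{equation}
with $b$ homogeneous of degree $0$. This expansion may be differentiated.

\subsection{Relative determinants}
Consider pseudodifferential operators $K$ of order $-2$ on $Y$, classical or with one logarithmic factor, whose principal symbol has mean zero on every cotangent circle. For these the limit $\tr K:=\lim_{t\to0}\Tr(Ke^{-t\Delta_h})$ exists. Commuting $e^{-t\Delta_h}$ with a pseudodifferential operator gains one order, and the commutator tends strongly to zero. So $\tr$ is invariant under cyclic permutations of products of total order $-2$. We set $\det(1+K)=e^{\tr K}\det_2(1+K)$, where $\det_2$ is the Hilbert--Schmidt determinant. For invertible elliptic families with $AB^{-1}-1$ of this type,
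\begin{equation}\label{dlog}
d\log\det(AB^{-1})=\tr\big(dA\,A^{-1}-dB\,B^{-1}\big).
\end{equation}
By \eqref{spin}, this applies to the scattering operators $S_1$ of $X\sqcup X$ and $S_2$ of $F$.

\subsection{The functional equation}
\begin{proposition}\label{fe}
As meromorphic functions of $\mu$,
\[
\frac{Z_X(1-\mu)^2}{Z_X(1+\mu)^2}=\pm\,\frac{Z_F(1-\mu)}{Z_F(1+\mu)}\;e^{-2V_R(X)\mu^3/3\pi}\,\det\big(S_1(\mu)S_2(\mu)^{-1}\big).
\]
\end{proposition}

\begin{proof}
By \cite[\S6]{PP}, $(Z'/Z)(1+\mu)$ is $2\mu$ times the finite part of the integral of $R(\mu)-R_{\hh^3}(\mu)$ over the diagonal. On the diagonal, $R_{\hh^3}(\mu)-R_{\hh^3}(-\mu)=-\mu/2\pi$. Write $E=E(\mu)$, $E'=E(-\mu)$ and $\nu=-x\pl_x$, and let a dot denote $\pl_\mu$. Then \eqref{expE} and Green's formula give
\begin{equation}\label{ms}
\pl_\mu\log\frac{Z(1+\mu)}{Z(1-\mu)}=\frac{\mu^2}{\pi}\FP\Vol(x>\eps)+\FP\int_{x=\eps}\int_Y\frac{E'\pl_\nu\dot E-\dot E\,\pl_\nu E'}{2\mu},
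\end{equation}
where $\FP$ is the constant term as $\eps\to0$. Take $\mu\in i\rr\setminus\{0\}$, insert \eqref{param}, and put
\[
Q(S)=\dot S(\mu)S(-\mu)+\tfrac1{2\mu}S(\mu)S(-\mu).
\]

Consider first the terms in which one factor is a smooth remainder. The other factor is then integrated against a smooth function of $y'$, and the singular part of $E$ has the expansion \eqref{expE} with $S^0$ in place of $S$. Only products of $x^{1+\mu}$ with $x^{1-\mu}$ produce a constant term. These terms therefore contribute $-\Tr(Q(S)-Q(S^0))$, the trace of a smoothing operator.

The remaining integrand is
\[
-\frac{\mu}{2\pi^2}\,\chi^2\,(3+2\mu\log\pk)\,\pk^2\,\pl_\nu\log\pk .
\]
We multiply it by the area form and take the difference between $X\sqcup X$ and $F$. By \eqref{area} and \eqref{spin}, the result is $A\log\eps+B$, where each of $A$ and $B$ is the sum of a term with mean zero on the circles $|v|=\text{const}$ and a term $O(\varrho^{-1}|\log\varrho|)$. After averaging over these circles, the integrals of $A$ and $B$ converge at a rate $O(\eps^{1/2})$. So the constant term is minus the principal value of the integral, over $Y\times Y$, of the products of kernels occurring in $Q(S_1^0)-Q(S_2^0)$.

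This principal value equals $\tr(Q(S_1^0)-Q(S_2^0))$. Indeed, for the part of order at most $-3$ both are the usual trace. The part of order $-2$ is linear in $q(y)$, so its contribution at $y$ vanishes in both regularizations by rotation invariance.

Adding up, the last terms of \eqref{ms} for the two manifolds differ by $-\tr(Q(S_1)-Q(S_2))$. Since $S(\mu)S(-\mu)=1$, this is $-\pl_\mu\log\det(S_1S_2^{-1})$ by \eqref{dlog}. It remains to integrate from $\mu=0$. There each $S_i(0)$ is an involution equal to $-1$ modulo a smoothing operator, so the determinant is $\pm1$.
\end{proof}

\subsection{The negative integers}
The operator $\tilde S(\mu)=2^{2\mu}\frac{\Gamma(\mu)}{\Gamma(-\mu)}S(\mu)$ is holomorphic at each integer $k\geq1$. Its value there is the differential operator $P_k$, given by $(-4\pl\db)^k$ in projective charts \cite{GrZ}. This formula defines $P_k=P_k^q$ for any $q$. For $q=0$ one has $P_k^0=\prod_{j=1}^k(\Delta_h+j(j-1))$. Let $\Pi_0$ be the orthogonal projection onto its kernel, the locally constant functions, and put
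\begin{equation}\label{defD}
\D_k=\det\big(P_k^q\,(P_k^0+\Pi_0)^{-1}\big).
\end{equation}
This is a product over the components of $Y$.

\begin{corollary}\label{integers}
If $P_k$ is invertible, then $Z_X$ vanishes at $1-k$ to order $|\chi(X)|k^2$, and
\[
\log|Z_X^*(1-k)|=-\frac{V_R(X)}{3\pi}k^3+\log\D_k+O(k^2\log k).
\]
\end{corollary}

\begin{proof}
Consider a component $Y_i$ of genus $g$. The zeta function of $Y_i\times\rr$ is $\prod_{j\geq0}Z_{Y_i}(s+j)$, where $Z_{Y_i}$ is the Selberg zeta function of the surface. Recall that $Z_{Y_i}$ vanishes to order $1$ at $s=1$, to order $2g-1$ at $s=0$, and to order $(2j+1)(2g-2)$ at $s=-j$ for $j\geq1$. By its functional equation, its leading coefficient at $-j$ is $e^{O(j)}$. So the product vanishes at $1-k$ to order $(2g-2)k^2+2$, with leading coefficient $e^{O(k^2)}$.

The operator $S_2$ commutes with $\Delta_h$. The eigenfunctions on $Y_i\times\rr$ which are constant along $Y_i$ are $e^{\pm\mu T}/\cosh T$. Hence, on the locally constant functions, $\tilde S_2(\mu)$ is an antidiagonal $2\times2$ block with entries $\Gamma(\mu)/\Gamma(-\mu)$. Its determinant has a double zero at $k$, with leading coefficient $e^{O(k\log k)}$. If these blocks are replaced by the identity, then $\det(S_1S_2^{-1})$ takes the value $\D_k^2$ at $\mu=k$. Now let $\mu\to k$ in Proposition \ref{fe}, and use $\chi(X)=\frac12\chi(Y)$.
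\end{proof}

\section{The operators $P_k$ and a ruled surface}\label{s:ruled}

In this section and the next, $Y$ denotes a single component, of genus $g$, and $K$ is its canonical bundle.

\subsection{The ruled surface}
A projective structure $q$ on $Y$ defines a ruled surface $\pi:M\to Y$. Its holomorphic coordinates are $(z,\bar w)$, where $z$ is a projective coordinate and $w$ lies in the Riemann sphere, and its transition maps are $(z,w)\mapsto(\gamma z,\gamma w)$. It contains the totally real surface $\dg=\{w=z\}$.

Let $L\to M$ be the line bundle whose sections are written $u(z,\bar w)\,dz^{1/2}d\bar w^{-1/2}$. No spin structure is needed here, because the transition factor $\overline{(cw+d)}/(cz+d)$ is defined on ${\rm PSL}_2(\cc)$. The bundle $U=\pi_*L$ has rank $2$ and degree $2g-2$. We put
\[
\V_k={\rm Sym}^{k-1}U\otimes K,\qquad\text{so that}\quad H^0(Y,\V_k)=H^0(M,L^{k-1}\otimes K).
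\]

\begin{lemma}\label{ample}
If $X$ is not exceptional, then $U$ is ample over every component of the boundary. In each deformation space, the exceptional manifolds lie in a proper real analytic subset.
\end{lemma}

\begin{proof}
By \cite{Ha}, $U$ is ample if $L$ has positive degree on every section of $\pi$. A section is an equivariant antiholomorphic map $w=f(z)$. If $f$ is constant, the degree is $g-1$. Otherwise the Riemann--Hurwitz formula shows that the degree is half the number of branch points of $f$. This proves the first claim.

Let $\mathcal T$ be the Teichm\"uller space of the boundary. For $(\tau,\tau')\in\mathcal T\times\overline{\mathcal T}$, form the ruled surface over $Y_\tau$ with the conjugate of the holonomy of $\tau'$. The existence of an unbranched section is a closed complex analytic condition on $(\tau,\tau')$. If it held on an open part of the diagonal, it would hold everywhere. One holonomy would then be realized by projective structures on all the surfaces $Y_\tau$. This is impossible, since the holonomy map is a local homeomorphism \cite{He}.
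\end{proof}

A \emph{weight} $\psi$ on $L$ is the local expression of a metric $|u|^2e^{-\psi}$. A Hermitian metric on $U$ induces a weight on $L$. For $m\in\hh^3$ put
\begin{equation}\label{beta}
\beta_m(z,w)=\log\frac{\pk(m,z)}{\pk(m,w)}=\log\frac{t^2+|\xi-w|^2}{t^2+|\xi-z|^2}.
\end{equation}
Under M\"obius maps acting on $(m,z,w)$, this transforms as a weight. So $\psi_T(z,w)=\beta_{m_T(z)}(z,w)$ is a weight on $L$, and it comes from a Hermitian metric $H_T$ on $U$.

We shall compare two norms on $H^0(Y,\V_k)$. One is the $L^2$ norm given by $H_T$ and $h$. The other is the conformally invariant norm
\[
\|u\|_\dg^2=\int_Y|u(z,\bar z)|^2\,dA(z),
\]
where $dA$ is Lebesgue measure. Let $\Gr_T$ and $\Gr_\dg$ be the Gram determinants of one basis for these norms. Let $\db_k$ be the Dolbeault operator of $\V_k$, and set
\[
J_k(q,T)=\log{\det}'(\db_k\db_k^*)+\log\frac{\Gr_\dg}{\Gr_T},
\]
where $\det'$ is the zeta-regularized product of the non-zero eigenvalues for the metrics $H_T$ and $h$.

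\subsection{Comparison of determinants}
\begin{proposition}\label{bgg}
Assume that $H^1(Y,\V_k)=0$ for the structure $q$. Then $P_k^q$ is invertible, and
\[
\log\D_k=J_k(q,T)-J_k(0,T)+O(k^3e^{-2T})+O_T(k\log k),
\]
where the first implied constant depends only on $Y$ and $q$.
\end{proposition}

\begin{proof}
\emph{Reduction to a scalar operator.} Write a smooth section of $\V_k$ as $u=\sum_{j<k}u_j(\bar w-\bar z)^j$. Then $\db_ku$ has coefficients $\db u_j-(j+1)u_{j+1}$. Put $\ev u=u_0$, and let $A=\db^k$ act on $u_0$. With the norm $\|\cdot\|_\dg$ on the source of $A$, we have $P_k=4^kAA^*$.

Let $\jmath u_0$ be the section with coefficients $\db^ju_0/j!$. Then $\db_k\jmath=\imath A$, where $\imath$ is the inclusion of the last coefficient, divided by $(k-1)!$. Solving the triangular system gives differential operators $p$ and $\mathfrak h$ with
\[
p\,\imath=1,\qquad p\,\db_k=A\ev,\qquad 1-\imath p=\db_k\mathfrak h,\qquad \ev\mathfrak h=0 .
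\]
Here $pv$ is a linear combination of the $\db^{k-1-j}v_j$. Thus $A$ and $\db_k$ have the same kernel and cokernel, and $P_k$ is invertible.

\emph{Variation of $q$.} We use the osculating M\"obius maps to identify the smooth bundles $\V_k$ for all $q$. Then $H_T$ does not depend on $q$, and $\V_k$ splits orthogonally into line bundles indexed by $j$. In this splitting
\[
\db_k=\db_0+\mathsf f+\bar q\,\mathsf e ,
\]
where $\db_0$ is diagonal, $\mathsf f$ lowers $j$ by one, and $\mathsf e$ raises $j$ by one. The norms of the basis vectors are proportional to $e^{-jT}\binom{k-1}{j}^{-1/2}$, so $\|\mathsf e\|=O(ke^{-T})$. Let $\delta$ denote a variation of $q$. Differentiating $\db_k\jmath=\imath A$ gives
\begin{equation}\label{deltaA}
\delta A=p\,(\delta\db_k)\,\jmath .
\end{equation}
This operator has order at most $k-2$.

Near a point where $A$ is onto, fix smooth linear functionals of $u_0$ which give coordinates on $\ker A$, and use the dual basis in the Gram determinants. Let $G$ be the right inverse of $A$ whose range is killed by these functionals. The corresponding right inverse of $\db_k$ is $\tilde G=\jmath Gp+\mathfrak h$. Now $G$ differs from $A^*(AA^*)^{-1}$ by its projection to the kernel, and this projection accounts for the variation of the Gram determinant. The same holds for $\tilde G$. Therefore
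\begin{equation}\label{var}
\delta\log\frac{\D_k}{\Gr_\dg}=2\RE\tr(\delta A\,G),\qquad
\delta\log\frac{\det(\db_k\db_k^*)}{\Gr_T}=2\RE\lim_{t\to0}\Tr\big(\delta\db_k\,\tilde Ge^{-t\db_k\db_k^*}\big).
\end{equation}

Using a partition of unity, write $G=G^0+G^\infty$, where $G^\infty$ is smoothing and the kernel of $G^0$ near the diagonal has the following form in every projective chart:
\[
(\bar z-\bar z')^{k-1}\Big(\frac1{(k-1)!\,\pi(z-z')}+\text{smooth}\Big).
\]
By \eqref{deltaA}, $G^\infty$ contributes equally to the two traces in \eqref{var}. The part $G^0$ contributes nothing to the first trace, because the kernel of $\delta A\,G^0$ is a multiple of $(\bar z-\bar z')/(z-z')$ plus terms vanishing on the diagonal.

For the second trace, use the frame of constant polynomials in $\bar w$. Off the diagonal, the kernel of $\jmath G^0p$ is ${\rm Id}/\pi(z-z')+R(z,z')$ with $R$ smooth. The entry of $R$ from index $j$ to index $i$ is obtained by differentiating a multiple of $(\bar z-\bar z')^{k-1}$ exactly $i+k-1-j$ times. It therefore vanishes on the diagonal if $i<j$.

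By Quillen's formula \cite[\S3]{Qu}, the regularized diagonal value of $\jmath G^0p+\mathfrak h$ is $R(z,z)\pm\vartheta/\pi$ plus a scalar, where $\vartheta$ is the matrix of the Chern connection in this frame. Modulo operators which do not lower $j$, we have $\vartheta=-q\,\mathsf e^*$. Since $\delta\db_k=\delta\bar q\,\mathsf e$ raises $j$, only this term survives in the trace, and $\Tr(\mathsf e\mathsf e^*)=O(k^3e^{-2T})$. Hence
\[
\delta\big(\log\D_k-J_k\big)=O\big(k^3e^{-2T}\|q\|\,\|\delta q\|\big).
\]

\emph{Integration.} On the complex line through $q$, the operator $A$ is onto except at isolated points. The difference $\log\D_k-J_k$ is the logarithm of the ratio of two Quillen metrics on the same determinant line, so it extends continuously across these points. At $q=0$ the cokernel is the line of constants. The limit there is thus $-J_k(0,T)$ plus the logarithm of the ratio of the two norms on that line, and this logarithm is $O_T(k\log k)$. Integrating from $0$ to $q$ ends the proof.
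\end{proof}

\section{Asymptotics of the determinants}\label{s:asym}

Put $dd^c=\frac i{2\pi}\pl\db$. For continuous quasi-plurisubharmonic weights on $L$, the Monge--Amp\`ere energy is
\[
\En(\psi_1,\psi_0)=\frac13\sum_{j=0}^2\int_M(\psi_1-\psi_0)\,(dd^c\psi_1)^j\wedge(dd^c\psi_0)^{2-j},
\]
with products in the sense of Bedford--Taylor. We use the following properties (see \cite{BB}). The energy is a cocycle, and its derivative in $\psi_1$ is $\int\dot\psi_1(dd^c\psi_1)^2$. It is continuous under uniform convergence when the Hessians have a common lower bound.

Now let $q$ be the structure given by $\Omega$. Let $\Lambda$ be the limit set and $\tilde C$ its convex hull. The \emph{Apollonian weight} is
\[
\alpha(z,w)=\sup_{\xi\in\Lambda}\,\log\frac{|w-\xi|^2}{|z-\xi|^2}=\sup_{m\in\tilde C}\beta_m(z,w).
\]
The two suprema agree because the level sets of $m\mapsto\beta_m(z,w)$ are the planes orthogonal to the geodesic from $w$ to $z$. By the first expression, $\alpha$ is a continuous plurisubharmonic weight on $L$ which vanishes on $\dg$. We equip $K$ with the continuous metric given by $\tau(z)=\max_{m\in\tilde C}\pk(m,z)$.

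\begin{lemma}\label{walsh}
There is $N$ such that for all $k\geq2$ and $u\in H^0(Y,\V_k)$,
\[
k^{-N}\|u\|_\dg^2\leq\sup_M|u|^2\tau^{-2}e^{-(k-1)\alpha}\leq k^N\|u\|_\dg^2 .
\]
\end{lemma}

\begin{proof}
The first inequality holds because $\alpha=0$ on $\dg$. In a projective chart, the mean of $u(z,\bar z)$ over the circle $|z|^2=t$ is a polynomial in $t$ of degree less than $k$. Expanding it in Legendre polynomials gives
\[
|u(0,0)|^2\leq\frac{k^2}{\pi r^2}\int_{|z|<r}|u(z,\bar z)|^2\,dA .
\]
So the supremum over $\dg$ is $O(k^2)\|u\|_\dg^2$.

Let $w\neq z$. After a M\"obius transformation, we may assume that $z=0$, $w=\infty$ and $\min_\Lambda|\xi|=1$. The quantity to be bounded is then $|u_*|^2\tau(0)^{-2}$, where $u_*$ is the coefficient of $\bar w^{k-1}$ in $u(0,\bar w)$. Let $r=1-1/k$. The function $\zeta^{k-1}u(\zeta,r^2/\zeta)$ is holomorphic for $|\zeta|<1$, and its value at $0$ is $r^{2k-2}u_*$. By the maximum principle,
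\[
|u_*|\leq r^{1-k}\max_{|\zeta|=r}|u(\zeta,\bar\zeta)| .
\]
Finally $r^{1-k}$ is bounded, and $\tau(\zeta)\leq k^2\tau(0)$ for $|\zeta|=r$ because $\tilde C$ lies outside the open unit half-ball.
\end{proof}

\begin{proposition}\label{asym}
Assume that $U$ is ample, or that $q=0$ and $\Lambda$ is a circle. Then for fixed $T$,
\[
J_k(q,T)=-\tfrac12k^3\,\En(\alpha,\psi_T)+o(k^3).
\]
\end{proposition}

\begin{proof}
The case $q=0$ is computed in Appendix \ref{app}. Assume that $U$ is ample. Then $H^1(Y,\V_k)=0$ for large $k$, and $U$ has a Hermitian metric $H_+$ of positive curvature \cite{CF}. The associated weight $\psi_+$ is strictly plurisubharmonic. By \cite{BV2}, $\log\det(\db_k\db_k^*)=O(k^2\log k)$ for this metric.

Let $H$ be a varying metric on $U$, with weight $\psi$. Denote by $H_k$ the induced metric on $\V_k$ and by $\Theta_k$ its curvature. By the anomaly formula \cite{BGS}, the derivative of $\log(\det(\db_k\db_k^*)/\Gr)$ is
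\begin{equation}\label{anomaly}
-\int_Y\Tr\Big(H_k^{-1}\dot H_k\Big(\frac{i\Theta_k}{2\pi}+\frac12c_1(TY,h)\Big)\Big)=\frac{k^3}2\int_M\dot\psi\,(dd^c\psi)^2+O(k^2).
\end{equation}
The equality holds because traces over symmetric powers are given to leading order by integrals over the fibres of $M$. Integrating from $H_+$ to $H_T$, we obtain
\begin{equation}\label{step1}
J_k(q,T)=\tfrac12k^3\En(\psi_T,\psi_+)+\log\frac{\Gr_\dg}{\Gr_+}+O(k^2\log k).
\end{equation}

For a smooth weight $\psi$, let $\Gr(\psi)$ be the Gram determinant of the $L^2$ norm over $M$ for a fixed volume form. Then $\log\Gr_+=\log\Gr(\psi_+)+O(k^2\log k)$. If $\psi$ is strictly plurisubharmonic, the Bergman density is $\frac12k^2(dd^c\psi)^2+O(k)$, uniformly in compact families \cite{MM}. Integrating along the segment from $\psi_+$ to $\psi$ gives
\[
\log\Gr(\psi)-\log\Gr(\psi_+)=-\tfrac12k^3\En(\psi,\psi_+)+O(k^2).
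\]
Since $L$ is ample and $\alpha$ is continuous and plurisubharmonic, Richberg's theorem provides such a $\psi$ with $|\psi-\alpha|<\eps$. The $L^2$ norm and the supremum norm for $\psi$ agree up to a power of $k$. As $\dim H^0=O(k^2)$, Lemma \ref{walsh} gives
\[
\log\Gr_\dg=\log\Gr(\psi)+O(\eps k^3)+O_\eps(k^2\log k).
\]
Insert this in \eqref{step1}, and let $k\to\infty$ and then $\eps\to0$.
\end{proof}

\section{Energy and dual volume}\label{s:energy}

We return to the whole boundary, and energies are summed over its components. Let $W\subset X$ be a compact neighbourhood of $C$ with smooth, strictly convex boundary. Let $B$ be the shape operator of $\pl W$ and let $\tilde W\subset\hh^3$ be the preimage of $W$. Put
\[
V^*(W)=\Vol(W)-\frac12\int_{\pl W}\Tr B,\qquad \alpha_W=\sup_{m\in\tilde W}\beta_m .
\]
The weight $\alpha_W$ is continuous and vanishes on $\dg$. For $w\neq z$ the supremum is attained at a single point, where $\pl\tilde W$ touches a plane orthogonal to the geodesic from $w$ to $z$. So $\alpha_W$ is smooth off $\dg$.

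In \eqref{beta}, the logarithm of the numerator is plurisubharmonic. The logarithm of the denominator is locally bounded in $C^2$, uniformly for $m\in\tilde W$. So the $\alpha_W$ are quasi-plurisubharmonic, uniformly while $W$ stays in a compact part of $X$.

\begin{proposition}\label{width}
One has $\displaystyle\En(\alpha_W,\alpha)=\frac2{3\pi}\big(V^*(W)-V^*(X)\big)$.
\end{proposition}

\begin{proof}
\emph{The Monge--Amp\`ere measure off $\dg$.} Move a given point of $M\setminus\dg$ to $z=\infty$, $w=0$, and put $\zeta=1/z$ and $N=t^2+|\xi|^2$. In the corresponding trivialization of $L$,
\[
\beta_m=\log\big(N-2\RE(\bar\xi w)+|w|^2\big)-\log\big(1-2\RE(\xi\zeta)+N|\zeta|^2\big).
\]
We may assume that the support plane is $\{N=1\}$. Let $(\xi_0,t_0)$ be the point of contact. Then $t_0=1/\cosh r$, where $r$ is its distance to the foot $(0,1)$ of the geodesic.

Expand $\beta_m$ at $\zeta=w=0$. The linear term is $-2\RE(\bar\xi(w-\bar\zeta))$, and the Hermitian part of the quadratic term is $t_0^2(|w|^2-|\zeta|^2)$. Along $\pl\tilde W$, the function $\log N$ has a non-degenerate maximum at $\xi_0$. Maximizing over $\xi$ therefore adds a real quadratic form in $w-\bar\zeta$. Hence the Levi form of $\alpha_W$ in the coordinates $(\zeta,\bar w)$ is
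\[
t_0^2(|w|^2-|\zeta|^2)+c\,|\bar w-\zeta|^2
\]
for some $c$. Its determinant is $-t_0^4$, whatever the value of $c$. So at this point
\[
(dd^c\alpha_W)^2=-\frac{2}{\pi^2\cosh^4r}\,dA(\zeta)\,dA(w).
\]

Parametrize $M\setminus\dg$ by the contact point $m\in\pl W$ and the foot $o$ of the geodesic in the support plane. The geodesic $(\zeta,w)$ has position $w+\bar\zeta$ and slope $\bar\zeta-w$ at $(0,1)$, and this linear change of variables has Jacobian $4$. Moving $o$ changes only the position. Moving $m$ rotates the plane about a line through $m$, and the induced change of slope at $o$ has Jacobian $\cosh r\,\det B$. With hyperbolic area forms $dm$ and $do$, we get
\[
dA(\zeta)\,dA(w)=\tfrac14\cosh r\,\det B\,dm\,do .
\]

\emph{Variation of $W$.} If $\pl W$ moves with normal speed $v$, then $\dot\alpha_W=2v/\cosh r$. The difference quotients converge uniformly on $M$, because they are bounded by a multiple of the distance to $\dg$. In particular $\dg$ does not contribute, and
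\[
\dot\En=-\frac1{\pi^2}\int_{\pl W}v\det B\,dm\int_{\hh^2}\frac{do}{\cosh^4r}=-\frac2{3\pi}\int_{\pl W}v\det B\,dm .
\]
On the other hand, the variation of $\int\Tr B$ is $\int v(2\det B+2)$, so the variation of $V^*(W)$ is $-\int v\det B$.

Any two such domains can be joined by a smooth family: push both far out by the normal flow, and interpolate the conformal metrics at infinity which define them. So $\En(\alpha_W,\alpha)-\frac2{3\pi}V^*(W)$ does not depend on $W$. Now let $W$ shrink to $C$. Then $\alpha_W\to\alpha$ uniformly, and $\int\Tr B\to\ell_b$ by Steiner's formula for the volumes of parallel sets. This gives the value of the constant.
\end{proof}

For large $T$, the domain $W_T=\{x\geq2e^{-T}\}$ is strictly convex.

\begin{lemma}\label{local}
There are universal constants $e_0,e_1$ such that, as $T\to\infty$,
\[
\En(\alpha_{W_T},\psi_T)=(e_0e^{2T}+e_1)\,{\rm Area}(Y,h)+O(e^{-T}).
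\]
\end{lemma}

\begin{proof}
Put $\eps=e^{-T}$ and fix $y\in Y$. Choose a projective coordinate centred at $y$ in which $m_T(y)=(0,1)$. In it $h/4\eps^2=e^{2\sigma}|dz|^2$, where
\[
\sigma=\eps^2\big(|z|^2+c\RE(q(y)z^2)\big)+O(\eps^3)
\]
in $C^\infty$ on compact sets, for an absolute constant $c$. When $\sigma=0$, the surface $\pl\tilde W_T$ is the horosphere $\{t=1\}$. For $z$ near $0$, the maximum of $\beta_m(z,w)/|w-z|$ on this horosphere is non-degenerate and is attained in a bounded region, uniformly up to $w=z$.

By convexity a local maximum is global. So over a neighbourhood of $z=0$, both weights depend only on $\sigma$ in a fixed disc. By the implicit function theorem, they depend smoothly on $\sigma$ as functions on the real blow-up of $\dg$. Their difference vanishes on $\dg$, and their Hessians have at most a simple pole there. So the integrand of $\En$ is smooth in polar coordinates around $\dg$.

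Its integral over the fibre $z=0$ is therefore a smooth functional of $\sigma$, of the form $e_0'+\eps^2(e_1'+\RE(e_2q(y)))+O(\eps^3)$. Rotation invariance forces $e_2=0$. It remains to integrate over $Y$ against $dA(z)=dv_h/4\eps^2$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{th1} and \ref{th2}]
By Lemma \ref{ample} and Proposition \ref{bgg}, $P_k$ is invertible for large $k$. Let $\En_X$ and $\En_F$ denote $\En(\alpha,\psi_T)$ for $X$ and for $F$; recall that $F$ has twice the boundary of $X$. Propositions \ref{bgg} and \ref{asym} give, for fixed $T$,
\[
\limsup_{k\to\infty}\Big|k^{-3}\log\D_k+\tfrac12\big(\En_X-\tfrac12\En_F\big)\Big|=O(e^{-2T}).
\]
We split each energy at $\alpha_{W_T}$ and apply Proposition \ref{width} and Lemma \ref{local}. Since $V^*(F)=0$, this yields
\[
\En_X-\tfrac12\En_F=\frac2{3\pi}\Big(V^*(X)-V^*(W_T^X)+\tfrac12V^*(W_T^F)\Big)+O(e^{-T}).
\]
The integral of $\Tr B$ over $\pl W_T$ is the $T$-derivative of its area. By \eqref{area}, the integrals for $X$ and for half of $F$ differ by $O(e^{-2T})$. Hence $V^*(W_T^X)-\frac12V^*(W_T^F)\to V_R(X)$. Letting $T\to\infty$ proves Theorem \ref{th2}. Theorem \ref{th1} follows from Corollary \ref{integers} with $k=n+1$, the two terms containing $V_R(X)$ cancelling.
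\end{proof}

\appendix
\section{Computation in the Fuchsian case}\label{app}

We prove Proposition \ref{asym} for $q=0$, with $Y$ a quotient of the unit disc. We show that
\begin{equation}\label{both}
-\tfrac12\En(\alpha,\psi_T)=(g-1)\Big(\frac{2T}3-\frac{e^{2T}}6-\frac16\Big)=\lim_{k\to\infty}k^{-3}J_k(0,T).
\end{equation}

\subsection{The energy}
Put $s=\log\big|\frac{w-z}{1-\bar zw}\big|^2$. Both weights have the form $f(s)+\log|1-\bar zw|^2-2\log(1-|z|^2)$, with
\[
f_T=\log(1+e^{2T+s}),\qquad f_\alpha=2\log(1+e^{s/2}).
\]
Let $p=f'$ and $\Phi=2p-p^2+p^2e^{-s}$. At $z=0$ the Levi determinant in the coordinates $(z,\bar w)$ is $e^{-s}\Phi'$. So off $\dg$, the Monge--Amp\`ere measure is $2(g-1)\,d\Phi$ in the variable $s$. Since $\dot f(-\infty)=0$ and $\Phi(+\infty)=1$, the derivative of the energy is $2(g-1)\int\dot p\,(1-\Phi)\,ds$. Therefore
\[
\En(\alpha,\psi_T)=\frac{2(g-1)}3\int_\rr\Big((1-p_T)^3-(1-p_\alpha)^3+e^{-s}p_T^3-e^{-s}p_\alpha^3\Big)ds .
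\]
The first two terms together integrate to $\frac32-2T$, the third to $\frac12e^{2T}$, and the last to $-1$. This is the first equality in \eqref{both}.

\subsection{The determinant}
For $q=0$, the line bundle of index $j$ in the splitting of $\V_k$ is $K^{k-j}$. In $H_T$-unitary frames, $\db_k$ is the direct sum of the Dolbeault operators of $K,\dots,K^k$ plus a fixed off-diagonal term multiplied by $e^T$.

The curvature is affine in $e^{2T}$, and the norm on the line $H^1(Y,\V_k)$ is a constant times $e^{\pm(k-1)T}$. So \eqref{anomaly} shows that
\[
J_k(0,T)=a_kT+b_ke^{2T}+c_k ,
\]
where $a_k/k^3$ and $b_k/k^3$ tend to the corresponding coefficients of $-\frac12\En(\alpha,\psi_T)$. We find $c_k$ by letting $T\to-\infty$ with $k$ fixed.

The dimensions of the kernel and the cokernel of $\db_k$ equal those of the split operator. So $\log\det'(\db_k\db_k^*)$ tends to the sum of the corresponding quantities for $K,\dots,K^k$. This sum is $O(k^2\log k)$ by \cite{BV1}.

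The space $H^0(Y,\V_k)$ splits, orthogonally for both norms, into copies of $H^0(Y,K^m)$ for $1\leq m\leq k$. In the $m$-th summand the last non-zero coefficient is $u_l$, with $l=k-m$, and it is a holomorphic $m$-differential. The Maass lowering operator from weight $j$ multiplies squared norms in this summand by $(j-m)(j+m-1)$. As $u_l=\db^lu_0/l!$, we get $\|u_l\|^2=\binom{k+m-1}{l}\|u_0\|^2$.

When $T\to-\infty$, the squared $H_T$-norm of $u$ is equivalent to $e^{-2lT}\binom{k-1}{l}^{-1}\|u_l\|^2$. Since $\dim H^0(Y,K^m)=(2m-1)(g-1)$ for $m\geq2$, Stirling's formula gives
\begin{align*}
c_k&=(g-1)\sum_{m=1}^k(2m-1)\log\frac{\binom{k-1}{k-m}}{\binom{k+m-1}{k-m}}+O(k^2\log k)\\
&=(g-1)k^3\int_0^12t\big(t\log4t-(1+t)\log(1+t)\big)dt+O(k^2\log k).
\end{align*}
The integral equals $(\frac43\log2-\frac29)-(\frac43\log2-\frac1{18})=-\frac16$. This proves \eqref{both}.

\begin{thebibliography}{BGS}
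\bibitem[Be]{Be} A. F. Beardon, \emph{The Apollonian metric of a domain in $\rr^n$}, in Quasiconformal mappings and analysis, Springer, 1998, 91--108.
\bibitem[BB]{BB} R. Berman, S. Boucksom, \emph{Growth of balls of holomorphic sections and energy at equilibrium}, Invent. Math. 181 (2010), 337--394.
\bibitem[BGS]{BGS} J.-M. Bismut, H. Gillet, C. Soul\'e, \emph{Analytic torsion and holomorphic determinant bundles III}, Comm. Math. Phys. 115 (1988), 301--351.
\bibitem[BV1]{BV1} J.-M. Bismut, E. Vasserot, \emph{The asymptotics of the Ray--Singer analytic torsion associated with high powers of a positive line bundle}, Comm. Math. Phys. 125 (1989), 355--367.
\bibitem[BV2]{BV2} J.-M. Bismut, E. Vasserot, \emph{The asymptotics of the Ray--Singer analytic torsion of the symmetric powers of a positive vector bundle}, Ann. Inst. Fourier 40 (1990), 835--848.
\bibitem[Bo]{Bo} D. Borthwick, \emph{Sharp geometric upper bounds on resonances for surfaces with hyperbolic ends}, Anal. PDE 5 (2012), 513--552.
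\bibitem[BBB]{BBB} M. Bridgeman, J. Brock, K. Bromberg, \emph{Schwarzian derivatives, projective structures, and the Weil--Petersson gradient flow for renormalized volume}, Duke Math. J. 168 (2019), 867--896.
\bibitem[BO]{BO} U. Bunke, M. Olbrich, \emph{Group cohomology and the singularities of the Selberg zeta function associated to a Kleinian group}, Ann. of Math. 149 (1999), 627--689.
\bibitem[CF]{CF} F. Campana, H. Flenner, \emph{A characterization of ample vector bundles on a curve}, Math. Ann. 287 (1990), 571--575.
\bibitem[Fr]{Fr} D. Fried, \emph{Analytic torsion and closed geodesics on hyperbolic manifolds}, Invent. Math. 84 (1986), 523--540.
\bibitem[GrZ]{GrZ} C. R. Graham, M. Zworski, \emph{Scattering matrix in conformal geometry}, Invent. Math. 152 (2003), 89--118.
\bibitem[Gu]{Gu} C. Guillarmou, \emph{Generalized Krein formula, determinants, and Selberg zeta function in even dimension}, Amer. J. Math. 131 (2009), 1359--1417.
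\bibitem[GMP]{GMP} C. Guillarmou, S. Moroianu, J. Park, \emph{Eta invariant and Selberg zeta function of odd type over convex co-compact hyperbolic manifolds}, Adv. Math. 225 (2010), 2464--2516.
\bibitem[GZ]{GZ} L. Guillop\'e, M. Zworski, \emph{Polynomial bounds on the number of resonances for some complete spaces of constant negative curvature near infinity}, Asymptotic Anal. 11 (1995), 1--22.
\bibitem[Ha]{Ha} R. Hartshorne, \emph{Ample vector bundles on curves}, Nagoya Math. J. 43 (1971), 73--89.
\bibitem[He]{He} D. Hejhal, \emph{Monodromy groups and linearly polymorphic functions}, Acta Math. 135 (1975), 1--55.
\bibitem[KS]{KS} K. Krasnov, J.-M. Schlenker, \emph{A symplectic map between hyperbolic and complex Teichm\"uller theory}, Duke Math. J. 150 (2009), 331--356.
\bibitem[Le]{Le} H. Lee, \emph{Regularized Ray--Singer analytic torsion on odd dimensional convex-cocompact hyperbolic manifolds}, arXiv:2611.20716.
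\bibitem[MM]{MM} X. Ma, G. Marinescu, \emph{Holomorphic Morse inequalities and Bergman kernels}, Birkh\"auser, 2007.
\bibitem[Ma]{Ma} F. Mazzoli, \emph{The dual Bonahon--Schl\"afli formula}, Algebr. Geom. Topol. 21 (2021), 279--315.
\bibitem[MT]{MT} A. McIntyre, L. Takhtajan, \emph{Holomorphic factorization of determinants of Laplacians on Riemann surfaces and a higher genus generalization of Kronecker's first limit formula}, Geom. Funct. Anal. 16 (2006), 1291--1323.
\bibitem[Mi]{Mi} J. Millson, \emph{Closed geodesics and the $\eta$-invariant}, Ann. of Math. 108 (1978), 1--39.
\bibitem[Mu]{Mu} W. M\"uller, \emph{The asymptotics of the Ray--Singer analytic torsion of hyperbolic $3$-manifolds}, in Metric and differential geometry, Birkh\"auser, 2012, 317--352.
\bibitem[PP]{PP} S. J. Patterson, P. Perry, \emph{The divisor of Selberg's zeta function for Kleinian groups}, Duke Math. J. 106 (2001), 321--390.
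\bibitem[Qu]{Qu} D. Quillen, \emph{Determinants of Cauchy--Riemann operators over a Riemann surface}, Funct. Anal. Appl. 19 (1985), 31--34.
\end{thebibliography}

\end{document}
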